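# Learning Massart Halfspaces from Õ(d/ε²) Examples, Without a Margin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time algorithm that learns halfspaces in dimension $d$ with $\eta$-Massart noise to error $\eta+\varepsilon$ from $\widetilde O(d(\eta+\varepsilon)/\varepsilon^2)$ examples. It needs no margin or distributional assumption. This answers a question of Chandrasekaran, Kontonis, Stavropoulos and Tian, and is new even for random classification noise. For $\eta$ bounded away from $1/2$, the output can be a halfspace. A statistical query lower bound matches the rate up to logarithmic factors.

## 1. Introduction

Let $D$ be a distribution on pairs $(x,y)$, where $x\in\mathbb Z^d$ has $b$-bit entries and $y\in\{\pm1\}$. It has *$\eta$-Massart noise* if some halfspace $f$ satisfies $\Pr[y\ne f(x)\mid x]\le\eta$ for every $x$. The marginal of $x$ is arbitrary, and the bound $\eta<1/2$ is given. *Random classification noise* (RCN) is the case of equality.

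The goal is a hypothesis $h$ with $\operatorname{err}(h):=\Pr[h(x)\neq y]\le\eta+\varepsilon$. Under RCN this is within $\varepsilon$ of optimal. Under Massart noise, there is strong evidence that efficient algorithms cannot guarantee substantially less [NT22, DKMR22].

### Previous results

- Polynomial-time learners using $\operatorname{poly}(d,b,1/\varepsilon)$ examples were given for RCN in [BFKV96, Coh97] and for Massart noise in [DGT19]. The learner of [CKMY20] is *proper*: it outputs a halfspace.
- Forster transforms remove the dependence on $b$, giving improper learners with $\operatorname{poly}(d/\varepsilon)$ examples [DKT21, DTK23]. In [DKT21], uniform convergence for a single transform already takes at least $d^2$ examples.
- With margin $\gamma$, $\widetilde O(1/(\gamma^2\varepsilon^2))$ examples suffice [DZ24, CKST24]. In general $\gamma$ can be exponentially small.
- For RCN with Gaussian marginals and constant $\eta$, [DDKWZ23] gives a worst-case upper bound of $\widetilde O(d/\varepsilon^2)$ and a statistical query (SQ) lower bound of about $\sqrt d/\varepsilon^2$. It leaves the $\sqrt d$ gap open; see also [MMV26].

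Chandrasekaran et al. [CKST24] ask for "efficient algorithms with sample complexities independent of the margin but still linear in the dimension $d$, e.g., with an $\approx d\epsilon^{-2}$ sample complexity."

### New results

**Theorem 1.** For $\eta\in[0,1/2)$ and $\varepsilon,\delta\in(0,1/4]$, there is an algorithm that draws
$$O\!\left(\frac{d(\eta+\varepsilon)}{\varepsilon^2}\log^5\frac d{\varepsilon\delta}\right)$$
examples and, with probability $1-\delta$, outputs $h$ with $\operatorname{err}(h)\le\eta+\varepsilon$. Training and evaluating $h$ take time $\operatorname{poly}(d,b,1/\varepsilon,\log(1/\delta))$.

**Theorem 2.** Let $\beta=1-2\eta$. The output in Theorem 1 can be made a halfspace using
$$O\!\left(\frac{d\sqrt{\eta+\varepsilon}}{\beta^3\varepsilon^{3/2}}\log^2\frac{db}{\beta\varepsilon\delta}\right)$$
further examples, in time also polynomial in $1/\beta$. So for $\eta$ bounded away from $1/2$, proper learning takes $\widetilde O(d(\eta+\varepsilon)/\varepsilon^2)$ examples.

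The oracle $\mathrm{VSTAT}(N)$ is the SQ proxy for $N$ examples [FGRVX17]. Given a $[0,1]$-valued function of $(x,y)$ with mean $\mu$, it returns any value within $\max\{1/N,\sqrt{\mu(1-\mu)/N}\}$ of $\mu$.

**Theorem 3.** Let $0<\varepsilon\le(1-2\eta)/40$, $q\ge2$, and $d\ge C\log^2(1/\varepsilon)\log(dq/\varepsilon)$. Suppose an algorithm learns halfspaces under $\mathcal N(0,I_d)$ with $\eta$-RCN to error $\eta+\varepsilon$, with probability $2/3$, using $q$ queries to $\mathrm{VSTAT}(N)$. Then
$$N=\Omega\!\left(\frac{d(\eta+\varepsilon)}{\varepsilon^2\log^2(1/\varepsilon)\log q}\right).$$

Throughout, $C$ denotes a sufficiently large absolute constant. We do not know whether a proper learner can match Theorem 1 when $\eta$ is very close to $1/2$.

### Approach

One rescaling of the data may expose only a $1/d$ fraction of the labels, so about $d$ rescalings are needed. Using fresh examples for each is too expensive. We reuse one sample, and keep its *labels* private so that their noise still looks random after adaptive use.

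Our method has a parallel in the private rescaling algorithm of Chu and Zhang [CZ26] for conic feasibility. They measure the privacy noise by its projections onto the relevant directions, rather than by its norm, which allows $\sqrt d$ times more noise. To similar effect, we rescale to nearly uniform leverage and optimize over an $\ell_1$ ball, so that only individual coordinates of the noise matter.

Composing $d$ independent releases would still lose a factor $\sqrt d$. Our main new step avoids this loss. We organize the rescalings so that the total squared movement of the data's column space is $\widetilde O(d)$. We then fold the noise of each release back into the labels, so that a later release pays only for this movement.

## 2. Preliminaries

It suffices to reach error $\eta+O(\varepsilon)$ with failure probability $O(\delta)$. For the upper bounds we assume $\eta\ge\varepsilon$, raising $\eta$ if necessary.

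**General position.** Append a coordinate $1$ to $x$, and call the new dimension $d$. The system $f(x)\langle w,x\rangle\ge2$ over the finite domain is feasible. By Cramer's rule it has a solution $w^*$ with $\|w^*\|_1\le W=2^{\operatorname{poly}(d,b)}$.

Replace each example $x$ by $x+\xi$, where $\xi$ is independent and uniform on a fine grid in $[0,1/W]^d$. The new distribution is $\eta$-Massart for $\operatorname{sign}\langle w^*,\cdot\rangle$, and its points satisfy $|\langle w^*,x\rangle|\ge1$. By Schwartz–Zippel and a union bound, polynomially many grid bits ensure that any $d$ of our examples are linearly independent, except with probability $\delta$. We assume this holds.

**Randomized hypotheses suffice.** Suppose a randomized classifier, whose coins include $\xi$, has error at most $\eta+\varepsilon$. By Markov's inequality, at least an $\varepsilon$ fraction of the coin settings have error at most $\eta+2\varepsilon$. Draw $O(\varepsilon^{-1}\log(1/\delta))$ settings and keep the best on $O(\eta\varepsilon^{-2}\log\frac1{\varepsilon\delta})$ fresh examples. By Chernoff bounds its error is $\eta+O(\varepsilon)$. For the classifier $\operatorname{sign}\langle w,x+\xi\rangle$, fixing $\xi$ gives a halfspace.

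**Lemma 4.** Let $X_1,\dots,X_n\in[0,1]$ be adapted to a filtration. Put $X=\sum_j X_j$ and $\mu=\sum_j\mathbb E[X_j\mid\text{past}]$. For $\alpha\in(0,1]$ and $L>0$, each of
$$X\le(1+\alpha)\mu+L/\alpha,\qquad \mu\le(1+\alpha)X+2L/\alpha$$
holds with probability at least $1-e^{-L}$.

*Proof.* For $\lambda=\pm\alpha$, the variable $\exp(\lambda X-(e^\lambda-1)\mu)$ has mean at most $1$. Apply Markov's inequality, using $e^\alpha-1\le\alpha(1+\alpha)$ and $1-e^{-\alpha}\ge\alpha/(1+\alpha)$. ∎

### 2.1 Private labels keep their noise rate

Fix points $x_1,\dots,x_m$. Let $F_i$ be the indicator that $y_i\neq\operatorname{sign}\langle w^*,x_i\rangle$. The $F_i$ are independent, with means $\eta_i\le\eta$. Write $y^{(i)}$ for $y$ with label $i$ flipped.

Consider a procedure that reads $y$ and writes a random transcript $\Pi$, which determines a set $S(\Pi)\subseteq[m]$. Call it **$(\alpha,\rho)$-safe for $S$** if
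$$\Pr_y[\Pi\in E]\le e^\alpha\Pr_{y^{(i)}}[\Pi\in E]+\rho$$
for all $y$, all $i$, and all events $E\subseteq\{i\in S(\Pi)\}$. Let $\Lambda$ be the log-likelihood ratio of $\Pi$ under $y$ versus $y^{(i)}$. Safety follows if $\Pr_y[i\in S,\ \Lambda>\alpha]\le\rho$ for all $y$ and $i$.

The next lemma is a form of the principle that privacy prevents overfitting [DFHPRR15]. Its proof is in the style of [SNJ23].

**Lemma 5.** Let $\Pi$ be $(\alpha,\rho)$-safe for $S$, with $\alpha\le1$. Let $a=a(\Pi)\in[0,\tau]^m$ be supported on $S(\Pi)$, with $\sum_i a_i\le1$. Except with probability $e^{-L}+m\rho/\alpha$,
$$\sum_ia_iF_i\le e^{3\alpha}\eta+\tau L/\alpha .$$

*Proof.* Put $q_i=\Pr[F_i=1\mid\Pi,F_1,\dots,F_{i-1}]$ and $E_i=\{i\in S,\ q_i>e^{2\alpha}\eta\}$. Fix all $F_j$ with $j\ne i$, and let $p_0,p_1$ be the probabilities of $E_i$ given $F_i=0,1$. Safety gives $p_1\le e^\alpha p_0+\rho$, and hence
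$$p_1\le e^\alpha\big(\eta_ip_1+(1-\eta_i)p_0\big)+\rho .$$
Multiplying by $\eta_i\le\eta$ and averaging,
$$e^{2\alpha}\eta\Pr[E_i]\le\Pr[E_i,\,F_i=1]\le\eta\,(e^\alpha\Pr[E_i]+\rho).$$
Thus $\Pr[E_i]\le\rho/\alpha$. If no $E_i$ occurs, then $\sum a_iq_i\le e^{2\alpha}\eta$. Apply Lemma 4 to the variables $a_iF_i/\tau$, revealing $\Pi$ first. ∎

### 2.2 Rescaling with little movement

For weights $\omega\in\mathbb R_{\ge0}^m$, define
$$v_\omega(w)=(\omega_i\langle w,x_i\rangle)_{i\le m},\qquad V_\omega=\{v_\omega(w):w\in\mathbb R^d\}.$$
Let $P_\omega$ be the orthogonal projector onto $V_\omega$. The *leverage* of $i$ is
$$\ell_i(\omega)=(P_\omega)_{ii}=\max_{0\ne v\in V_\omega}v_i^2/\|v\|_2^2 .$$
The leverages sum to $\dim V_\omega\le d$. The variational formula shows that multiplying $\omega_i$ by $s\in[0,1]$ multiplies $\ell_i$ by at least $s^2$ and decreases no other leverage.

For $\tau,\theta\in(0,1]$, define the following routine, a variant of the reweighting in [CLMMPS15].

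> **Flatten**$(\omega,\tau,\theta)$: while some $\ell_i(\omega)>\tau$, divide the first such $\omega_i$ by $1+\theta$.

**Lemma 6.**

(a) If all leverages are at most $\tau$, then $\|v\|_\infty\le\tau\|v\|_1$ for every $v\in V_\omega$.

(b) If $\omega$ has at least $5d/\tau$ nonzero entries, then Flatten changes at most $4d/\tau$ entries. It stops in time polynomial in the input length and $1/\theta$.

(c) Suppose all $\ell_i(\omega)\le\tau$. Obtain $\omega'$ by zeroing $k$ entries and then running Flatten$(\cdot,(1+\theta)^3\tau,\theta)$. Then
$$\|P_\omega-P_{\omega'}\|_F^2\le16\tau k/\theta .$$

*Proof.* (a) We have $\|v\|_\infty^2\le\tau\|v\|_2^2\le\tau\|v\|_\infty\|v\|_1$.

(b) Once an entry has been changed, its leverage stays at least $\tau/(1+\theta)^2\ge\tau/4$. This gives the count. Hence some set $I$ of $d$ nonzero entries never changes. By general position,
$$\ell_i\le\omega_i^2\,x_i^\top\Big(\sum_{j\in I}\omega_j^2x_jx_j^\top\Big)^{-1}x_i .$$
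So no nonzero weight falls below $2^{-\mathrm{poly}}$ times the smallest nonzero initial weight, where the polynomial does not depend on $\omega$. This bounds the number of steps.

(c) Let $T$ be the set of entries changed by Flatten, and let $J$ be its union with the zeroed entries. Leverages outside $J$ do not decrease, and the total leverage does not increase. Therefore
$$(1+\theta)\tau|T|\le\sum_{i\in J}\ell_i(\omega')\le\sum_{i\in J}\ell_i(\omega)\le\tau(|T|+k).$$
It follows that $|J|\le2k/\theta$.

Zeroing the coordinates in $J$ maps $V_\omega$ and $V_{\omega'}$ onto the same subspace. Let $Q$ be its projector, and let $P$ be either $P_\omega$ or $P_{\omega'}$. Since $\operatorname{rank}Q\le\operatorname{rank}P$,
$$\|P-Q\|_F^2\le2\operatorname{tr}P-2\operatorname{tr}PQ=2\|(I-Q)P\|_F^2\le2\sum_{i\in J}P_{ii}\le2\tau|J| .$$
The middle inequality follows by zeroing the $J$-coordinates of an orthonormal basis of the range of $P$. The triangle inequality now gives $\|P_\omega-P_{\omega'}\|_F^2\le8\tau|J|$. ∎

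## 3. Predicting a quarter of a sample

In this section $\eta\in(0,1]$ is any upper bound on the flip probabilities. Let $\alpha\in(0,1]$, and assume
$$L\ge100\ln m,\qquad m\ge C_0\,\frac{dL^3}{\alpha^2\eta},\qquad C_0=14000. \tag{1}$$
Set
$$\tau=\frac{201d}m,\qquad \tau_j=\frac{10d}m\Big(1+\frac1L\Big)^{3j},\qquad \sigma^2=\frac{\alpha^2\eta^2}{2\tau L^3},\qquad B=68\tau L^2 .$$
Then $\tau_j\le\tau$ for $j\le L$, and $\tau\le\alpha^2\eta/(66L^3)$.

We index rounds by the binary tree used in private counting [DNPR10, CSS11], and account for privacy separately for each label, as in [FZ21]. For $t\ge1$, let $p(t)$ be $t$ with its lowest binary $1$ erased, and let $j(t)$ be the number of ones in $t$. Put $p(0)=-1$. Let $e_i$ be the $i$th standard basis vector.

### The procedure

Initialize $U=[m]$, $\tilde y_{-1}=y$ and $R_{-1}=I$. Run the following rounds $t=0,1,\dots$ until $\lfloor m/4\rfloor$ predictions have been made.

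1. **Rescale.** For $t=0$, let $\omega^0=\mathrm{Flatten}(\mathbf 1,\tau_0,1/L)$. For $t\ge1$, zero the entries of $\omega^{p(t)}$ outside $U$ and apply $\mathrm{Flatten}(\cdot,\tau_{j(t)},1/L)$ to obtain $\omega^t$. Write $V_t$ and $P_t$ for its subspace and projector.

2. **Release.** Draw $g_t\sim\mathcal N(0,I_m)$ and set
$$\tilde y_t=\tilde y_{p(t)}+\sigma P_tg_t,\qquad z_t=P_t\tilde y_t .$$
Obtain $\hat z_t$ by unbiased random rounding of each coordinate of $z_t$ to an adjacent multiple of $\alpha\eta$.

3. **Charge.** Set
$$A_t=P_tR_{p(t)},\qquad R_t=(I-P_t)R_{p(t)},\qquad c_i(t)=\sum_{s\le t}\|A_se_i\|_2^2 .$$

4. **Remove one point.** If some $i\in U$ has $c_i(t)>B$, remove the first such $i$ without a prediction. Otherwise, maximize $\langle\hat z_t,v\rangle$ over $v\in V_t$ with $\|v\|_1\le1$. This is a linear program, and we take an optimizer with $\|v\|_1=1$. Draw $i$ with probability $|v_i|$, predict $\operatorname{sign}(v_i)$ for it, and remove it from $U$.

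The transcript consists of the $z_t$, the $\hat z_t$, the removals and the predictions. It does not include $g_t$ or $\tilde y_t$.

**Lemma 7.** For every $y$, the procedure stops within $m/2$ rounds.

*Proof.* While $t<m/2$, we have $|U|\ge5d/\tau_0$, so Lemma 6 applies. Exactly $t-p(t)$ points are removed between rounds $p(t)$ and $t$. Each $R_s$ is a product of orthogonal projectors, and for $s\ge0$ its leftmost factor is $I-P_s$. So for $t\ge1$,
$$\|A_t\|_F^2\le\|P_t(I-P_{p(t)})\|_F^2\le\|P_t-P_{p(t)}\|_F^2\le16\tau L\,(t-p(t)).$$
Each power $2^k$ equals $t-p(t)$ for at most $m/2^k$ values of $t$. Hence $\sum_{t\ge1}(t-p(t))\le mL$. Since $\|A_0\|_F^2=d$,
$$\sum_ic_i(t)\le d+16\tau mL^2\le Bm/4 .$$
So fewer than $m/4$ points are removed without a prediction. ∎

**Lemma 8.** For each $t$, the transcript through round $t$ is $(\alpha,e^{-L})$-safe for $\{i:c_i(t)\le B\}$. After termination, we regard the transcript and charges as frozen.

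*Proof.* Since $\tilde y_s=(I-P_s)\tilde y_{p(s)}+z_s$, induction gives
$$\tilde y_s=R_sy+(\text{a function of the transcript through round }s).$$
Thus, given $y$ and the earlier transcript, $z_s$ is Gaussian on $V_s$ with covariance $\sigma^2P_s$. Its mean is $A_sy$ plus a function of the earlier transcript. All other steps see $y$ only through the transcript.

Put $\Delta_s=2y_iA_se_i/\sigma$. This vector lies in $V_s$ and is determined before $g_s$ is drawn. Under $y$, the log-likelihood ratio is $\Lambda=M+\Sigma/2$, where
$$M=\sum_{s\le t}\langle\Delta_s,g_s\rangle,\qquad \Sigma=\sum_{s\le t}\|\Delta_s\|_2^2=4c_i(t)/\sigma^2 .$$
If $c_i(t)\le B$, then
$$\Sigma\le\frac{544\,\tau^2L^5}{\alpha^2\eta^2}\le\frac{\alpha^2}{8L}.$$
If also $\Lambda>\alpha$, then $M>\alpha/2$. With $\lambda=4L/\alpha$, these two bounds give $\lambda M-\lambda^2\Sigma/2>L$. But $\mathbb E\exp(\lambda M-\lambda^2\Sigma/2)=1$, so this event has probability at most $e^{-L}$. ∎

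**Lemma 9.** With probability at least $1-e^{-L/3}$ over $y$, the expected number of predictions that disagree with $y$ is at most $e^{7\alpha}\eta m/4$. The expectation is over the procedure's coins.

*Proof.* We use two estimates.

First, each coordinate of $\sigma P_tg_t$ is conditionally Gaussian with variance at most $\sigma^2\tau$. It exceeds $\alpha\eta/L$ in absolute value with probability at most $2e^{-L}$. If this never happens, then $\|\tilde y_t-y\|_\infty\le\alpha\eta$, because the path from $t$ to the root has at most $L$ nodes. For $v\in V_t$ we have $\langle z_t,v\rangle=\langle\tilde y_t,v\rangle$, so
$$|\langle\hat z_t-y,v\rangle|\le2\alpha\eta\|v\|_1\qquad\text{for all }v\in V_t. \tag{2}$$

Second, let $v^*$ be $v_{\omega^t}(w^*)$ normalized to $\|v^*\|_1=1$. In a round that makes a prediction, $v^*$ is supported on indices with $c_i(t)\le B$. Also $\|v^*\|_\infty\le\tau$ by Lemma 6(a). Apply Lemma 5 with $a=|v^*|$ if round $t$ makes a prediction, and $a=0$ otherwise. Except with probability $(1+m/\alpha)e^{-L}$,
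$$\sum_i|v_i^*|F_i\le e^{3\alpha}\eta+\tau L/\alpha\le(e^{3\alpha}+\alpha)\eta. \tag{3}$$

Given $y$ and everything before the draw in Step 4, the prediction is wrong with probability $(1-\langle y,v\rangle)/2$. By (2) and optimality of $v$, we have $\langle y,v\rangle\ge\langle y,v^*\rangle-4\alpha\eta$. So by (3), this probability is at most
$$\sum_i|v^*_i|F_i+2\alpha\eta\le(e^{3\alpha}+3\alpha)\eta\le e^{6\alpha}\eta .$$

The probability that (2) or (3) ever fails is at most $2m^3e^{-L}\le e^{-2L/3}$. By Markov's inequality, with probability $1-e^{-L/3}$ over $y$, the conditional failure probability is at most $e^{-L/3}\le\alpha\eta$. For such $y$, the expected number of errors is at most $(m/4)(e^{6\alpha}+\alpha)\eta\le e^{7\alpha}\eta m/4$. ∎

**Running time.** The weights and matrices are rational, have polynomial bit length, and depend only on the points and the order of removals. The Gaussians affect the output only through the random rounding, whose law is Lipschitz in $z_t$. So polynomially many random bits simulate the output to exponentially small total variation distance, in polynomial time.

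## 4. Proof of Theorem 1

For a list $Z$ of $m-1$ labelled examples, define a randomized partial classifier $H_Z$ as follows. Given $x$, append $(x,+1)$ to $Z$, shuffle the list, and run the procedure. Return the prediction made for $x$, or $\bot$ if there is none. On inputs not in general position, also return $\bot$ if the procedure fails or exceeds its time bound.

**Lemma 10.** Assume (1), and fix $m$ points in general position. Let $Z_{-i}$ be the labelled sample without example $i$. With probability at least $1-e^{-L/3}$ over the labels,
$$\frac1m\sum_i\Pr[H_{Z_{-i}}(x_i)=-y_i]\le\frac{e^{8\alpha}\eta}4,\qquad \frac1m\sum_i\Pr[H_{Z_{-i}}(x_i)\ne\bot]\ge\frac{e^{-2\alpha}}4 .$$

*Proof.* Regard the shuffle as part of the coins; the proofs of Lemmas 8 and 9 are unaffected. Computing $H_{Z_{-i}}(x_i)$ runs the procedure on either $y$ or $y^{(i)}$.

The event that $i$ receives a specified prediction in round $t$ implies $c_i(t)\le B$. Apply Lemma 8 and sum over $t$. Compared with the run on $y$, each probability in the statement changes by at most a factor $e^{\alpha}$ and an additive $me^{-L}$.

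By Lemma 9, the first average is at most $e^{7\alpha}\eta/4$ for the run on $y$. More precisely, its proof gives $(e^{6\alpha}\eta+e^{-L/3})/4$. The two averages are therefore at most and at least, respectively,
$$\tfrac14e^\alpha\big(e^{6\alpha}\eta+e^{-L/3}\big)+me^{-L},\qquad e^{-\alpha}\big(\tfrac14-\tfrac1m-me^{-L}\big).$$
Condition (1) gives $e^{-L/3}+4me^{-L}\le\alpha\eta$ and $4/m+4me^{-L}\le\alpha/2$, and the claim follows. ∎

We pass to the population using the reverse-martingale argument of [ACSZ23].

**Lemma 11.** Let $L\ge100\ln(2n)$ and $r=C_0dL^3/n$. From $2n$ examples we can construct a randomized partial classifier $H$ with
$$\Pr[H(x)\ne\bot]\ge\tfrac16,\qquad \Pr[H(x)\ne y\mid H(x)\ne\bot]\le\eta+O(\sqrt{\eta r}+r).$$
Apart from failure of general position, the failure probability is at most $e^{-L/4}$.

*Proof.* Put $\eta'=\eta+256r$ and $\alpha=\sqrt{r/\eta'}\le1/16$. If $\eta'>1$, always predict $+1$. Otherwise (1) holds with $\eta'$ in place of $\eta$ for every $n<m\le2n$.

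Let the examples be $Z_1,\dots,Z_{2n}$. The classifier $H$ chooses $m$ uniformly in $(n,2n]$ and applies $H_{Z_{<m}}$.

Let $X_m$ be the probability, over coins, that $H_{Z_{<m}}(x_m)=-y_m$. We compute its conditional mean in two filtrations.

- Reveal the examples in increasing order. The conditional mean of $X_m$ is the population probability that $H_{Z_{<m}}$ makes a wrong prediction.
- Reveal the unordered sample, and then $Z_{2n},Z_{2n-1},\dots$. By exchangeability, the conditional mean of $X_m$ is the first average of Lemma 10 for $Z_1,\dots,Z_m$.

Apply Lemma 4 in each filtration, and Lemma 10 for each $m$. This gives
$$\Pr[H(x)=-y]\le(1+\alpha)^2\frac{e^{8\alpha}\eta'}4+\frac{4L}{\alpha n}\le\frac{e^{11\alpha}\eta'}4 .$$
The same argument, applied to the probability of making a prediction, gives
$$\Pr[H(x)\ne\bot]\ge(1+\alpha)^{-2}\Big(\frac{e^{-2\alpha}}4-\frac{4L}{\alpha n}\Big)\ge\frac{e^{-5\alpha}}4\ge\frac16 .$$
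The conditional error is therefore at most $e^{16\alpha}\eta'\le\eta'+32\sqrt{r\eta'}$. The failure probability is at most $ne^{-L/3}+4e^{-L}\le e^{-L/4}$. ∎

Now we build a decision list, as in [DGT19]. Set
$$L=\Big\lceil C\log\frac d{\varepsilon\delta}\Big\rceil,\qquad K=\lceil6\ln(1/\varepsilon)\rceil,\qquad N=\Big\lceil dL^3\Big(\frac\eta{\varepsilon^2}+\frac K\varepsilon\Big)\Big\rceil .$$
In stage $k=0,\dots,K-1$, draw $N$ fresh examples. Keep those on which all earlier classifiers abstain, using fresh coins for each evaluation, and apply Lemma 11 to them. Abstention is independent of $y$ given $x$, so the retained examples are i.i.d. and $\eta$-Massart. The final classifier returns the first prediction made, or $+1$ if there is none.

Let $\mu_k$ be the probability that an example reaches stage $k$. Once $\mu_k\le\varepsilon$, the rest of the list contributes at most $\varepsilon$ to the error. Until then, with high probability, stage $k$ retains at least $\mu_kN/2$ examples and $\mu_{k+1}\le\frac56\mu_k$. In particular $\mu_K\le\varepsilon$.

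Put $r_0=dL^3/N\le\min\{\varepsilon^2/\eta,\ \varepsilon/K\}$. With probability $1-O(\delta)$, the total error is at most
$$\varepsilon+\sum_{k:\,\mu_k>\varepsilon}\Big[\eta(\mu_k-\mu_{k+1})+O\big(\sqrt{\eta r_0\mu_k}+r_0\big)\Big]\le\eta+O(\varepsilon).$$
We used $KN=O(d\eta L^5/\varepsilon^2)$ examples. Fixing the coins as in Section 2 proves Theorem 1. ∎

## 5. Proper learning: proof of Theorem 2

As in [CKMY20], we distill an improper classifier into a halfspace, computing cutting planes on the set where the two disagree. To reuse one sample for all cuts, we maintain synthetic labels in the manner of [HR10]. We charge a label only when a test involving it fires, as in [KMS21, CL23].

Let $h$ be a classifier from Section 4 with error at most $\eta+\varepsilon$ on the perturbed distribution. We now set
$$L=C\log\frac{db}{\beta\varepsilon\delta},\qquad \gamma=\frac\beta{20},\qquad \tau=\frac{\gamma^3}{60L^2}\sqrt{\frac\varepsilon\eta},\qquad B=\frac{\gamma^4}{80L^3}.$$
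Draw
$$m=\Big\lceil\frac{5d}{\tau\varepsilon}+\frac{Cd\eta}{\varepsilon^2}\log\frac1{\varepsilon\delta}\Big\rceil$$
fresh examples and let $h_i=h(x_i)$. With probability $1-\delta$, we have $h_i\ne y_i$ for at most $(\eta+2\varepsilon)m$ indices. Given the points and the $h_i$, the flips $F_i$ remain independent with means at most $\eta$.

### The algorithm

Initialize $\hat y=(h_i)_i$ and all charges $c_i=0$. To **test** a vector $u$, release a Poisson variable $N$ with mean
$$\pi=L\min\Big\{1,\ \exp\Big(\frac L\gamma\big(\langle u,y-\hat y\rangle-2\gamma\big)\Big)\Big\}.$$
Add $Nu_i^2$ to each $c_i$. If $N\ge1$, the test *fires*, and we add $(\gamma/\tau)u$ to $\hat y$.

Run the ellipsoid method starting from the ball of radius $W+1$. At its current centre $w$, perform the following **pass**. If the centre is $0$, use $w=e_1$ instead.

1. Let $G=\{i:c_i\le B,\ h_i\langle w,x_i\rangle<0\}$. If $|G|<5d/\tau$, output $w$.
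2. Start with weights $1/|\langle w,x_i\rangle|$ on $G$ and $0$ elsewhere. Apply $\mathrm{Flatten}(\cdot,\tau,1)$ to obtain $\omega$.
3. Test the $2m$ vectors $\pm P_\omega e_i$. If any test fires, start a new pass at the same centre.
4. Let $v=v_\omega(w)$. If $\langle\hat y,v\rangle\ge2\gamma\|v\|_1$, output $w$. Otherwise return the cut $\langle a,\cdot\rangle\ge0$, where
$$a=\sum_i\omega_i\big(\hat y_i-2\gamma\operatorname{sign}(v_i)\big)x_i .$$

In the last case $\langle a,w\rangle<0$. So $a\ne0$, and the centre has nonpositive inner product with $a$.

We use the standard guarantee of the ellipsoid method [GLS88]. If all cuts retain a fixed ball of radius $r$ inside the starting ball, then there are at most $\operatorname{poly}(d,\log(W/r))$ cuts, and all centres have polynomial bit length. Let $Q$ be this bound for $r=\gamma/(1+\max_i\|x_i\|_2)$. We abort after $Q+12\eta m\tau/\gamma^2+1$ passes. The number of tests is then at most $e^{L/10}$.

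Every tested vector satisfies $\|u\|_2^2\le\tau$ and $\|u\|_\infty\le\tau$, because $P_\omega$ is a projector with diagonal at most $\tau$. The Poisson variables can be sampled to exponentially small total variation error in polynomial time.

### Safety

We claim that the transcript at the start of any fixed pass is $(\gamma,e^{-L})$-safe for $\{i:c_i\le B\}$.

Given the earlier transcript, flipping $y_i$ changes $\pi$ to $\pi e^{-s}$, where $|s|\le2L|u_i|/\gamma$. The test contributes $\Delta=Ns+\pi(e^{-s}-1)$ to the log-likelihood ratio $\Lambda$.

Put $\lambda=2L/\gamma$ and $\kappa=4L^2|u_i|/\gamma^2$, so that $|\lambda s|\le\kappa\le1/5$. Using $e^z\le1+z+z^2$ for $|z|\le1$,
$$\begin{aligned}\ln\mathbb E\,e^{\lambda\Delta-5\kappa^2N}&=\pi\big[e^{\lambda s-5\kappa^2}-1+\lambda(e^{-s}-1)\big]\\&\le\pi\big[(\lambda s-5\kappa^2+4\kappa^2)+(-\lambda s+\kappa^2)\big]=0 .\end{aligned}$$
The terms $5\kappa^2N$ sum to $Lc_i/B$. Hence $\mathbb E\exp(\lambda\Lambda-Lc_i/B)\le1$. Markov's inequality gives $\Pr[c_i\le B,\ \Lambda>\gamma]\le e^{-L}$, proving the claim.

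### Few labels exceed their budget

With probability $1-\delta$, every test satisfies the following:

- it does not fire if $\langle u,y-\hat y\rangle<\gamma$;
- it fires if $\langle u,y-\hat y\rangle\ge2\gamma$;
- it has $N\le3L$.

Indeed, for one test these fail with probability at most $Le^{-L}$, $e^{-L}$ and $e^{-L}$, respectively.

Each firing then decreases $\|y-\hat y\|_2^2$ by at least $2\gamma^2/\tau-\gamma^2/\tau=\gamma^2/\tau$. This quantity starts at most $4(\eta+2\varepsilon)m\le12\eta m$. So there are at most $12\eta m\tau/\gamma^2$ firings, and
$$\sum_ic_i\le3L\tau\cdot\frac{12\eta m\tau}{\gamma^2}\le\varepsilon mB .$$
At most $\varepsilon m$ indices ever have $c_i>B$.

Moreover, a pass that reaches Step 4 has $\|P_\omega(y-\hat y)\|_\infty\le2\gamma$. Therefore
$$|\langle y-\hat y,v'\rangle|\le2\gamma\|v'\|_1\qquad\text{for all }v'\in V_\omega. \tag{4}$$

### The cuts are valid

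Let $v^*=v_\omega(w^*)$. The weights $\omega$ are determined at the start of the pass and are supported on indices with $c_i\le B$ at that time. By Lemmas 5 and 6(a), with probability $1-\delta$ every pass satisfies
$$\langle y,v^*\rangle\ge\big(1-2e^{3\gamma}\eta-2\tau L/\gamma\big)\|v^*\|_1\ge(\beta-5\gamma)\|v^*\|_1=15\gamma\|v^*\|_1 .$$

Suppose $\|w'-w^*\|_2\le r$, and let $v'=v_\omega(w')$. Since $|\langle w^*,x_i\rangle|\ge1$, we have $\|v'-v^*\|_1\le\gamma\|v^*\|_1$. By (4),
$$\langle a,w'\rangle\ge\langle y,v'\rangle-4\gamma\|v'\|_1\ge\big(14\gamma-4\gamma(1+\gamma)\big)\|v^*\|_1>0 .$$
Every cut thus retains the ball of radius $r$ around $w^*$. Each pass ends in a firing, a cut or an output, so the algorithm outputs some $w\neq0$ before it aborts.

### The output is accurate

Outside $G$, the halfspace $w$ agrees with the $h_i$, with two kinds of exception. There are at most $\varepsilon m$ indices with $c_i>B$, and fewer than $d\le\varepsilon m$ indices with $\langle w,x_i\rangle=0$.

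On $G$, the number of errors of $w$ minus that of $h$ equals $\sum_{i\in G}y_ih_i$. If we stop in Step 1, this is less than $5d/\tau\le\varepsilon m$.

If we stop in Step 4, then $\langle y,v\rangle\ge0$ by (4). On $G$ we have $v_i=-\rho_ih_i$ with $\rho_i\in(0,1]$. By Lemma 6(b), $\rho_i\ne1$ for at most $4d/\tau$ indices. Hence
$$\sum_{i\in G}y_ih_i\le-\langle y,v\rangle+4d/\tau\le\varepsilon m .$$

In both cases $w$ has empirical error at most $\eta+5\varepsilon$.

The relative-deviation VC bound [Vap98] states that, with probability $1-\delta$, every halfspace with empirical error $\hat e$ has true error at most $\hat e+O(\sqrt{\hat e\nu}+\nu)$, where $\nu=(d\log(m/d)+\log(1/\delta))/m$. Here $\nu=O(\varepsilon^2/\eta)$, so $w$ has error $\eta+O(\varepsilon)$. Fixing $\xi$ as in Section 2 proves Theorem 2. ∎

## 6. The lower bound: proof of Theorem 3

We use biased Gaussian halfspaces, as in [DDKWZ23]. The improvement comes from averaging *signed* correlations.

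Put $\beta=1-2\eta$ and $p=4\varepsilon/\beta\le1/10$. Choose $t$ with $\Pr[\mathcal N(0,1)\ge t]=p$. Then $1\le t\le\sqrt{2\ln(1/\varepsilon)}$, and the normal density satisfies $\varphi(t)\le2tp$.

For a unit vector $w$, let $D_w$ be the $\eta$-RCN distribution whose target is positive on $\{\langle w,x\rangle\ge t\}$. Put $\chi_w(x)=\mathbf 1\{\langle w,x\rangle\ge t\}-p$. Norms and inner products of functions are taken in Gaussian $L^2$. Let $\zeta=1/(6(q+1))$.

**Lemma 12.** There is $s=O\big(pt^2\sqrt{\log(q)/d}\big)$ such that, for every $\psi\in L^2$, a uniform unit vector $w$ satisfies $|\langle\psi,\chi_w\rangle|\le s\|\psi\|$ with probability at least $1-2\zeta$.

*Proof.* Let $A$ be a subset of the sphere of measure at least $\zeta$. Draw $w,w'$ independently and uniformly from $A$, and put $\rho=\langle w,w'\rangle$. For every unit vector $u$,
$$\Pr[|\langle u,w\rangle|>z]\le2e^{-dz^2/2}/\zeta .$$
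Integrating gives $\mathbb E\langle u,w\rangle^2=O(\log(q)/d)$. So both $\mathbb E\rho^2$ and $\mathbb E\rho=\|\mathbb Ew\|_2^2$ are $O(\log(q)/d)$. The assumption on $d$ also gives $\Pr[|\rho|>1/(2t^2)]\le p^2/d$.

The correlation $\langle\chi_w,\chi_{w'}\rangle$ is a function $K(\rho)$ with $K(0)=0$ and $|K|\le1$. By Plackett's identity, its derivative is the bivariate normal density at $(t,t)$:
$$K'(\rho)=\frac{e^{-t^2/(1+\rho)}}{2\pi\sqrt{1-\rho^2}}.$$
For $|\rho|\le1/(2t^2)$, this equals $\varphi(t)^2(1+O(t^2|\rho|))$. So for all $\rho$,
$$K(\rho)\le\varphi(t)^2\big(\rho+O(t^2\rho^2)\big)+2\cdot\mathbf 1\{|\rho|>1/(2t^2)\}.$$
Taking expectations,
$$\|\mathbb E_{w\in A}\chi_w\|^2=\mathbb EK(\rho)=O(p^2t^4\log(q)/d).$$
Let $s^2$ be this bound. By Cauchy–Schwarz, neither of the sets $\{w:\pm\langle\psi,\chi_w\rangle>s\|\psi\|\}$ can have measure at least $\zeta$. ∎

Let $D_0$ have Gaussian $x$ and an independent label with $\Pr[y=1]=\eta_0:=\eta+4\varepsilon\le1/2$. Fix the algorithm's coins and answer every query by its mean under $D_0$. This determines $q$ queries and an output $h$, none of which depends on $w$.

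Consider a query $\phi$, with means $\mu_0$ under $D_0$ and $\mu_w$ under $D_w$. Put $\psi(x)=\phi(x,1)-\phi(x,-1)$. Then
$$\Delta:=|\mu_w-\mu_0|=\beta|\langle\psi,\chi_w\rangle|,\qquad \mu_0(1-\mu_0)\ge\operatorname{Var}_{D_0}\phi\ge\tfrac12\eta_0\|\psi\|^2 .$$
If $\mu_0$ is an illegal $\mathrm{VSTAT}(N)$ answer for $D_w$, then
$$\mu_0(1-\mu_0)\le\mu_w(1-\mu_w)+\Delta<2N\Delta^2 .$$
Suppose $N\le\eta_0/(4\beta^2s^2)$. Then an illegal answer forces $|\langle\psi,\chi_w\rangle|>s\|\psi\|$. By Lemma 12, each answer is illegal for at most a $2\zeta$ fraction of the vectors $w$.

Finally, suppose $h$ has error at most $\eta+\varepsilon$ under $D_w$. Then it disagrees with the target on mass at most $\varepsilon/\beta=p/4$. So $\psi=\mathbf 1\{h=1\}$ satisfies
$$\langle\psi,\chi_w\rangle\ge\tfrac34p-\tfrac54p^2\ge p/2>s\ge s\|\psi\|,$$
where $p/2>s$ by the assumption on $d$. This too holds for at most a $2\zeta$ fraction of $w$.

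Consider the oracle that answers $\mu_0$ whenever that is legal. Against it, the success probability averaged over $w$ and the coins is at most $2\zeta(q+1)=1/3$. A successful algorithm must therefore have
$$N>\frac{\eta_0}{4\beta^2s^2}=\Omega\!\left(\frac{d(\eta+\varepsilon)}{\varepsilon^2t^4\log q}\right).$$
Since $t^2\le2\ln(1/\varepsilon)$, this proves Theorem 3. ∎

## References

- [ACSZ23] I. Aden-Ali, Y. Cherapanamjeri, A. Shetty, N. Zhivotovskiy. Optimal PAC bounds without uniform convergence. FOCS 2023.
- [BFKV96] A. Blum, A. Frieze, R. Kannan, S. Vempala. A polynomial-time algorithm for learning noisy linear threshold functions. FOCS 1996.
- [CKMY20] S. Chen, F. Koehler, A. Moitra, M. Yau. Classification under misspecification. arXiv:2006.04787.
- [CKST24] G. Chandrasekaran, V. Kontonis, K. Stavropoulos, K. Tian. Learning noisy halfspaces with a margin: Massart is no harder than random. NeurIPS 2024; arXiv:2501.09851.
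- [CL23] E. Cohen, X. Lyu. The target-charging technique for privacy analysis across interactive computations. NeurIPS 2023.
- [CLMMPS15] M. Cohen, Y. T. Lee, C. Musco, C. Musco, R. Peng, A. Sidford. Uniform sampling for matrix approximation. ITCS 2015.
- [Coh97] E. Cohen. Learning noisy perceptrons by a perceptron in polynomial time. FOCS 1997.
- [CSS11] T.-H. H. Chan, E. Shi, D. Song. Private and continual release of statistics. ACM TISSEC, 2011.
- [CZ26] D. Chu, R. Zhang. Row-private symmetric cone programming: scale-efficient algorithm and lower bound. arXiv:2611.40177.
- [DDKWZ23] I. Diakonikolas, J. Diakonikolas, D. Kane, P. Wang, N. Zarifis. Near-optimal bounds for learning Gaussian halfspaces with random classification noise. arXiv:2307.08438.
- [DFHPRR15] C. Dwork, V. Feldman, M. Hardt, T. Pitassi, O. Reingold, A. Roth. Preserving statistical validity in adaptive data analysis. STOC 2015.
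- [DGT19] I. Diakonikolas, T. Gouleakis, C. Tzamos. Distribution-independent PAC learning of halfspaces with Massart noise. arXiv:1906.10075.
- [DKMR22] I. Diakonikolas, D. Kane, P. Manurangsi, L. Ren. Cryptographic hardness of learning halfspaces with Massart noise. arXiv:2207.14266.
- [DKT21] I. Diakonikolas, D. Kane, C. Tzamos. Forster decomposition and learning halfspaces with noise. arXiv:2107.05582.
- [DNPR10] C. Dwork, M. Naor, T. Pitassi, G. Rothblum. Differential privacy under continual observation. STOC 2010.
- [DTK23] I. Diakonikolas, C. Tzamos, D. Kane. A strongly polynomial algorithm for approximate Forster transforms and its application to halfspace learning. arXiv:2212.03008.
- [DZ24] I. Diakonikolas, N. Zarifis. A near-optimal algorithm for learning margin halfspaces with Massart noise. NeurIPS 2024; arXiv:2501.09691.
- [FGRVX17] V. Feldman, E. Grigorescu, L. Reyzin, S. Vempala, Y. Xiao. Statistical algorithms and a lower bound for detecting planted cliques. JACM, 2017.
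- [FZ21] V. Feldman, T. Zrnic. Individual privacy accounting via a Rényi filter. NeurIPS 2021.
- [GLS88] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*, Chapter 3. Springer, 1988.
- [HR10] M. Hardt, G. Rothblum. A multiplicative weights mechanism for privacy-preserving data analysis. FOCS 2010.
- [KMS21] H. Kaplan, Y. Mansour, U. Stemmer. The sparse vector technique, revisited. COLT 2021.
- [MMV26] A. Mazumdar, P. Mukherjee, H. Vardhan. Rare-tail statistics for learning biased Gaussian halfspaces with label noise. arXiv:2611.24181.
- [NT22] R. Nasser, S. Tiegel. Optimal SQ lower bounds for learning halfspaces with Massart noise. arXiv:2201.09818.
- [SNJ23] T. Steinke, M. Nasr, M. Jagielski. Privacy auditing with one (1) training run. NeurIPS 2023.
- [Vap98] V. Vapnik. *Statistical Learning Theory*, Chapter 4. Wiley, 1998.
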